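\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\SAut{\operatorname{SAut}}
\newcommand\Out{\operatorname{Out}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\IA{\operatorname{IA}}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\M{\mathcal M}
\newcommand\I{\mathcal I}
\newcommand\T{\mathcal T}
\newcommand\ba{\mathbf a}
\newcommand\bc{\mathbf c}

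\title[Low-dimensional representations]{On the low-dimensional representations of the automorphism groups of free groups and the mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex representation of $\Aut(F_n)$ of dimension less than $2^{\lfloor n/6\rfloor/2}$ is polynomial in the sense of Habiro and Katada, that is, its composition factors are algebraic $\GL(n,\Z)$-representations. We prove the analogous result for the mapping class group of genus $g$ in dimension less than $6^{\lfloor g/3\rfloor}$. The earlier classifications had ranges at most quadratic in $n$ and linear in $g$, and no range that grows faster than exponentially is possible. In particular, a faithful linear representation of a mapping class group must have dimension exponential in the genus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
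\tableofcontents

\section{Introduction}

Let $F_n$ be a free group of rank $n$. Let $\M_g$ (resp.\ $\M_{g,1}$) be the mapping class group of a compact oriented surface of genus $g$ without boundary (resp.\ with one boundary component). The actions on first homology give exact sequences
\begin{gather*}
1\to\IA_n\to\Aut(F_n)\to\GL(n,\Z)\to1,\\
1\to\I_{g,1}\to\M_{g,1}\to\Sp(2g,\Z)\to1,
\end{gather*}
where $\I_{g,1}$ is the Torelli group.

Habiro and Katada \cite[Definition 5.1]{HK} call an $\Aut(F_n)$-module \emph{polynomial} if it has finite length and its composition factors are pulled back from algebraic $\GL(n,\Z)$-representations. We use this word over $\C$, and also for mapping class groups, with $\Sp(2g,\Z)$ in place of $\GL(n,\Z)$. Such modules are the coefficients in the study of the stable cohomology of $\IA_n$ in \cite{HK}. The stable rational homology of the Torelli group consists of algebraic representations, by a theorem of Gaifullin \cite{Gaifullin}. It is natural to ask how much of the representation theory of these groups is polynomial.

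Potapchik and Rapinchuk \cite{PR} classified the representations of $\Aut(F_n)$ of dimension at most $2n-2$. Kielak \cite{Kielak} proved that for $n\ge6$ the representations of $\Out(F_n)$ of dimension less than $\binom{n+1}{2}$ factor through $\GL(n,\Z)$. For $g\ge3$, Franks and Handel \cite{FH} proved that the representations of the mapping class group of dimension less than $2g$ are trivial. Korkmaz \cite{Korkmaz} treated dimension $2g$ and excluded faithful representations up to dimension $3g-3$. In large genus, Kasahara \cite{Kasahara} treated dimension $2g+1$, and Kaufmann, Salter, Zhang and Zhong \cite{KSZZ} reached dimension $4g-4$. These are the best ranges that we know of.

In this paper, we prove that all representations are polynomial up to an exponential dimension. All representations are complex and finite-dimensional.

\subsection{Representations of $\Aut(F_n)$}

\begin{theorem}[Theorem \ref{thmAut}]\label{introAut}
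Let $n\ge6$. Every representation of $\Aut(F_n)$ of dimension less than $2^{\lfloor n/6\rfloor/2}$ is polynomial. In particular, $\IA_n$ acts on it unipotently.
\end{theorem}

The same then holds for the quotient $\Out(F_n)$. One cannot replace ``unipotently'' by ``trivially'', as the action on the group algebra of $F_n$ modulo the cube of the augmentation ideal shows.

\subsection{Representations of the mapping class groups}

\begin{theorem}[Theorem \ref{thmMod}]\label{introMod}
Let $g\ge3$. Every representation of $\M_g$ or $\M_{g,1}$ of dimension less than $6^{\lfloor g/3\rfloor}$ is polynomial. In particular, the Torelli group acts on it unipotently.
\end{theorem}

Thus the irreducible representations in this range are exactly the irreducible algebraic representations of $\Sp(2g,\C)$ in this range. The bound exceeds $4g-4$ for all $g\ge6$.

\begin{remark}\label{sharp}
The permutation representation of $\GL(n,\mathbb F_2)$ on nonzero vectors has a non-polynomial summand of dimension $2^n-2$. The group $\Sp(2g,\mathbb F_3)$ has a Weil representation of dimension $(3^g-1)/2$. Hence our theorems show that, in both cases, the least dimension of a non-polynomial representation grows exponentially. We do not determine the optimal bases of the exponentials.
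\end{remark}

\subsection{Applications}

The following corollaries are proved in Section \ref{secApp}.

\begin{corollary}\label{corFaithful}
For $g\ge3$, a faithful representation of $\M_g$ or $\M_{g,1}$ has dimension at least $6^{\lfloor g/3\rfloor}$.
\end{corollary}

Whether such a representation exists is not decided here.

\begin{corollary}\label{corRigid}
Let $\Gamma$ be one of $\Aut(F_n)$, $\M_g$ and $\M_{g,1}$. In the range of Theorem \ref{introAut} or \ref{introMod}, the group $\Gamma$ has finitely many irreducible representations $V$ up to isomorphism, and each of them satisfies $H^1(\Gamma,\End V)=0$.
\end{corollary}

The next corollary is an analogue, up to isogeny, of Farb's rigidity theorem for the period map \cite{Farb}, which concerns relative dimension at most $g$.

\begin{corollary}\label{corAbelian}
Let $g\ge3$. A polarized abelian scheme of relative dimension less than $\frac12\,6^{\lfloor g/3\rfloor}$ over the complex moduli stack of smooth curves of genus $g$ is isogenous to the product of a power of the universal Jacobian and a constant abelian variety.
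\end{corollary}

\subsection{Methods}

The dimension bound forces long products $\prod(\gamma_i-1)$ to vanish when the $\gamma_i$ have disjoint supports. This is a finite degree condition in the spirit of the cross-effects of Eilenberg and Mac Lane.

For $\Aut(F_n)$, we deduce that large groups of transvections act unipotently. We then imitate Steinberg's proof of the centrality of $K_2$, using a variant of the Birman kernel of Day and Putman \cite{DP}.

For the mapping class group, the last nonzero product gives a vector attached to a system of disjoint curves. We take such a vector with as few curves as possible and show that it depends only on their homology classes. The case of one curve is close to the bi-affine representations of \cite{KSZZ}.

\subsection{Organization of the paper}

Section \ref{secPre} contains preliminaries on representations. Theorem \ref{introAut} is proved in Section \ref{secAut}. Section \ref{secCurves} collects facts about curves on surfaces, and Theorem \ref{introMod} is proved in Section \ref{secMod}. Section \ref{secApp} contains the applications and a question.

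\section{Algebraic representations and commuting subgroups}\label{secPre}

We use superrigidity in the following form.

\begin{theorem}[Bass--Milnor--Serre {\cite[Section 16]{BMS}}]\label{BMS}
Every representation of $\SL(n,\Z)$, $n\ge3$, or of $\Sp(2g,\Z)$, $g\ge2$, is semisimple. Every irreducible one has the form $A\otimes B$, where $A$ is algebraic and $B$ has finite image.
\end{theorem}

A subgroup of $\GL(V)$ is \emph{unipotent} if it acts trivially on the successive quotients of some flag. If $U$ and $U'$ are unipotent and $U'$ normalizes $U$, then $UU'$ is unipotent. A nilpotent subgroup generated by unipotent elements is unipotent, since its Zariski closure is connected and nilpotent, hence the product of a torus and a unipotent group.

\begin{lemma}\label{degree}
Let $G_1,\dots,G_m$ be perfect groups whose nontrivial irreducible representations have dimension at least $D$. If $V$ is a representation of $G_1\times\dots\times G_m$ with $\dim V<D^m$, then
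\[
(\gamma_1-1)\cdots(\gamma_m-1)V=0\qquad\text{for all }\gamma_i\in G_i.
\]
\end{lemma}

\begin{proof}
Let $I_i$ be the augmentation ideal of $\C[G_i]$. Since $G_i$ is perfect, $I_i^2=I_i$. Thus $W=I_1\cdots I_mV$ satisfies $I_iW=W$ for all $i$. If $W\ne0$, then it has an irreducible quotient $V_1\boxtimes\dots\boxtimes V_m$, in which every $V_i$ is nontrivial. This gives $\dim V\ge D^m$.
\end{proof}

\section{Low-dimensional representations of $\Aut(F_n)$}\label{secAut}

In this section, $n\ge6$, $k=\lfloor n/6\rfloor$, and $\rho:\Aut(F_n)\to\GL(V)$ is a representation with $(\dim V)^2<2^k$.

Fix a basis of $F_n$. For a subset $Y$ of it, we regard $\Aut(F_Y)$ as the subgroup fixing the other basis elements. For a basis element $x$ and a word $w$ not involving $x$, define automorphisms
\[
R_{x,w}:x\mapsto xw,\qquad L_{x,w}:x\mapsto w^{-1}x,
\]
which fix the other basis elements. Both are multiplicative in $w$. The group $\SAut(F_Y)$ of automorphisms of determinant $1$ is generated by the $R_{s,t}$ and $L_{s,t}$ with $s,t\in Y$, and it is perfect if $|Y|\ge3$. By Magnus \cite{Magnus}, $\IA_n$ is generated by the \emph{Magnus generators} $R_{s,t}L_{s,t}$ and $R_{s,[t,u]}$.

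\subsection{Natural homomorphisms}

A homomorphism $\theta:F_Y\to\GL(V)$ is called \emph{natural} if $\rho(\alpha)\theta(w)\rho(\alpha)^{-1}=\theta(\alpha(w))$ for all $\alpha\in\Aut(F_Y)$. For example, $w\mapsto\rho(R_{x,w})$ and $w\mapsto\rho(L_{x,w})$ are natural if $x\notin Y$.

\begin{lemma}\label{natural}
If $|Y|\ge3k$, then the images of all natural homomorphisms $F_Y\to\GL(V)$ together generate a unipotent group.
\end{lemma}

\begin{proof}
Let $\theta_1,\dots,\theta_k$ be natural and let $w_1,\dots,w_k\in Y$, not necessarily distinct. It suffices to prove
\begin{equation}\label{goal}
\prod_{i=1}^k(\theta_i(w_i)-1)=0,
\end{equation}
where products are taken in increasing order. By naturality, we may apply any automorphism of $F_Y$ to the arguments in an identity among the $\theta_i$.

Take $k$ disjoint triples in $Y$, and elements $p_i\ne z_i$ of the $i$th triple. Apply Lemma \ref{degree}, with $D=2$, to the conjugation action on $\End V$ of the $k$ corresponding copies of $\SAut(F_3)$. Letting $\prod_i(R_{p_i,z_i}-1)$ act on $\prod_i\theta_i(p_i)$, we obtain
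\begin{equation}\label{first}
\prod_{i=1}^k\theta_i(p_i)(\theta_i(z_i)-1)=0.
\end{equation}
This holds for any $2k$ distinct elements $p_i,z_i$ of $Y$.

Suppose first that all $\theta_i$ equal one natural homomorphism $\theta$. Put $q_i=p_1\cdots p_i$, and apply the automorphism $z_i\mapsto q_i^{-1}z_iq_i$ to \eqref{first}. Cancelling $\theta(q_k)$ on the right gives $\prod_i(\theta(z_i)-1)=0$. Hence
\begin{equation}\label{one}
1=\sum_{\emptyset\ne J\subset\{1,\dots,k\}}(-1)^{|J|+1}\theta(z_J),\qquad z_J=\prod_{i\in J}z_i.
\end{equation}

We return to the general case. Choose the $p_i,z_i$ different from all the $w_l$. For each subset of the indices, substitute $z_iw_i$ for $z_i$ at those indices in \eqref{first}, and take the alternating sum over the subsets. Then apply the automorphism $p_i\mapsto p_iz_i^{-1}$. The result is
\[
\prod_{i=1}^k\theta_i(p_i)(\theta_i(w_i)-1)=0,
\]
in which the $z_l$ do not occur. For $J\ne\emptyset$, some automorphism sends $p_1$ to $z_J$ and fixes $p_2,\dots,p_k$ and all the $w_l$. So we may replace $\theta_1(p_1)$ by $\theta_1(z_J)$, and hence by $1$, using \eqref{one}. Removing $p_2,\dots,p_k$ in turn in the same way, we obtain \eqref{goal}.
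\end{proof}

Taking for $Y$ the complement of one basis element, we see that $\rho(R_{s,t})$ and the images of the Magnus generators are unipotent.

\subsection{The IA-automorphism group of a free factor}

Let $X$ be a set of $3k$ basis elements, and let $\IA_X\subset\Aut(F_X)$ be the IA-automorphism group of $F_X$.

\begin{proposition}\label{local}
The group $\rho(\IA_X)$ is unipotent.
\end{proposition}

\begin{proof}
Let $Y$ be the complement of $X$ in the basis, so that $|Y|\ge3k$, and fix $y\in Y$. For $w\in F_X$, let $C_w$ fix $X$ and send each $y'\in Y$ to $w^{-1}y'w$. Set
\[
K=\langle R_{x,y},\,L_{x,y},\,C_x\mid x\in X\rangle,\qquad Q=\{R_{y,w}\mid w\in F_X\}.
\]
Lemma \ref{natural} for $X$ shows that $\rho(Q)$ and $\{\rho(C_w)\}_{w\in F_X}$ are unipotent groups. Each $C_w$ commutes with $\Aut(F_Y)$. So Lemma \ref{natural} for $Y$ shows that the conjugates of the $\rho(R_{x,y})$ and $\rho(L_{x,y})$ by the $\rho(C_w)$ generate a unipotent group. Therefore $\rho(K)$ is unipotent.

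The group $\Aut(F_X)$ normalizes $Q$, and $\IA_X$ acts trivially on the abelianization of $Q$. We claim that $\Aut(F_X)$ also normalizes $K$. It normalizes $\{C_w\}$. Permutations of $X$ permute the generators of $K$, and the inversion of $x$ exchanges $R_{x,y}$ and $L_{x,y}$. For $\nu=R_{s,t}$ with $s,t\in X$, a direct computation gives
\begin{align*}
\nu R_{s,y}\nu^{-1}&=C_t^{-1}R_{s,y}C_t,\\
\nu R_{t,y}\nu^{-1}&=R_{t,y}\,C_t^{-1}R_{s,y}^{-1}C_t,\\
\nu L_{t,y}\nu^{-1}&=L_{t,y}R_{s,y},
\end{align*}
and $\nu$ commutes with the remaining $R_{x,y}$ and $L_{x,y}$. These automorphisms generate $\Aut(F_X)$ as a monoid, which proves the claim.

Let $r_x,l_x,c_x$ be the classes of $R_{x,y},L_{x,y},C_x$ in the abelianization of $K$. By the above formulas, each $r_x+l_x$ is fixed by $\SAut(F_X)$. Modulo these elements, the $c_x$ transform as the basis of $H_1(F_X)$, and the $r_x$ as the dual basis. Hence $\IA_X$ acts nilpotently on the abelianization of $K$.

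It follows that $\IA_X$ acts nilpotently on each lower central quotient of the nilpotent groups $\rho(K)$ and $\rho(Q)$. A group of automorphisms acting trivially on the factors of a finite normal series is nilpotent. So some term $\gamma_c(\IA_X)$ of the lower central series has image commuting with $\rho(K)$ and $\rho(Q)$. On the other hand,
\[
R_{y,t}R_{s,y}R_{y,t}^{-1}=R_{s,y}R_{s,t},\qquad R_{y,t}L_{s,y}R_{y,t}^{-1}=L_{s,y}L_{s,t},
\]
so $\langle K,Q\rangle$ contains $\SAut(F_X)$. Thus $\rho(\gamma_{c+1}(\IA_X))=1$. The group $\rho(\IA_X)$ is therefore nilpotent, and it is generated by unipotent elements.
\end{proof}

\subsection{Proof of Theorem \ref{introAut}}

\begin{theorem}\label{thmAut}
The group $\rho(\IA_n)$ is unipotent, and $V$ is polynomial.
\end{theorem}

\begin{proof}
Let $\mathfrak u\subset\End V$ be the Lie algebra of the Zariski closure of $\rho(\IA_X)$. It is nilpotent by Proposition \ref{local}. Put $H=H_1(F_X,\C)$. We have $H_1(\IA_X,\C)\cong H^*\otimes\bigwedge^2H$ (see \cite{Kawazumi}). Hence the $k$th lower central quotient of $\mathfrak u$ is an $\SL(3k,\Z)$-equivariant quotient of $(H^*\otimes\bigwedge^2H)^{\otimes k}$. By Zariski density, it is an algebraic $\SL(3k,\C)$-representation with the same central character as $\bigwedge^kH$. A nonzero representation with this central character has all the weights of the minuscule representation $\bigwedge^kH$. So its dimension is at least $\binom{3k}{k}\ge3^k>(\dim V)^2$. Therefore this quotient vanishes, and $\rho(\gamma_k(\IA_X))=1$.

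Any $k$ Magnus generators of $\IA_n$ involve at most $3k$ basis elements, so they lie in a conjugate of $\IA_X$. Thus $\rho$ kills all their $k$-fold commutators, and $\rho(\gamma_k(\IA_n))=1$. Being nilpotent and generated by unipotent elements, $\rho(\IA_n)$ is unipotent.

Since $\IA_n$ is normal, it acts trivially on each composition factor $W$ of $V$. Let $A\otimes B$ be an irreducible $\SL(n,\Z)$-summand of $W$, as in Theorem \ref{BMS}. Elementary matrices act unipotently on $A\otimes B$ and on $A$, and with finite order on $B$. So $B$ is trivial. The representation $A$ extends to an algebraic representation $\tilde A$ of $\GL(n,\C)$, and $W$ is $\tilde A$ or $\tilde A\otimes\det$.
\end{proof}

\section{Curves on surfaces}\label{secCurves}

Let $\Sigma$ be a connected compact oriented surface of genus $h\ge2$ with $s\ge1$ boundary components, and let $\M(\Sigma)$ be its mapping class group relative to the boundary. A \emph{curve} is an isotopy class of oriented simple closed curves, and $\bar a$ is the reverse of $a$. A \emph{block} is a connected subsurface with one boundary component. We choose signs so that the Dehn twist $T_b$ acts on homology by $x\mapsto x+\langle b,x\rangle b$.

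We freely use the change of coordinates principle \cite[Section 1.3]{FM}. We also use that, on a surface of positive genus, every homology class that is primitive modulo the boundary classes is represented by a nonseparating curve \cite{MP}. Such classes generate the first homology.

\subsection{Lickorish systems}

Regard $\Sigma$ as a row of $h$ handles. A \emph{Lickorish system} $\T$ consists of the following nonseparating curves:
\begin{itemize}
\item longitudes $l_1,\dots,l_h$ and meridians $m_1,\dots,m_h$;
\item curves $k_1,\dots,k_{h-1}$, where $m_i,k_i,m_{i+1}$ bound a pair of pants;
\item $s-1$ further meridians of the last handle, each of which bounds a pair of pants together with the preceding meridian and a boundary component.
\end{itemize}
Any two of these curves meet at most once, and their twists generate $\M(\Sigma)$; see \cite[Section 4.4]{FM}. The following properties are read off from this configuration.
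\begin{enumerate}
\item[(T1)] The map $\Z^{\T}\to H_1(\Sigma)$ is onto. Its kernel is generated by the \emph{pants relations}, that is, the oriented boundaries $\pm m_i\pm k_i\pm m_{i+1}$. Each of them lies in a block of genus $2$.
\item[(T2)] The curve $m_1$ meets only $l_1$. Hence, if two curves $a$ and $b$ meet once, then $T_b$ and the stabilizer of $a$ generate $\M(\Sigma)$.
\item[(T3)] If $s\ge3$, then, given an arc joining two distinct boundary components, we can choose $\T$ to meet it in exactly one point. Indeed, the arc can be taken to cross one of the further meridians.
\end{enumerate}

\begin{lemma}\label{linear}
Let $f$ be an equivariant map from the set of nonseparating curves to an $\M(\Sigma)$-module $M$. Suppose that
\begin{equation}\label{transv}
f(\bar a)=-f(a),\qquad f(T_ba)=f(a)+\langle b,a\rangle f(b)
\end{equation}
whenever $a$ and $b$ meet once. Then the value of $f$ on each pants relation is fixed by $\M(\Sigma)$. If these values are zero, then $f(a)=L([a])$ for an equivariant homomorphism $L:H_1(\Sigma)\to M$.
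\end{lemma}

\begin{proof}
Extend $f$ linearly to $\Z^{\T}$. For $z\in\T$ and $x\in\Z^{\T}$, we have $T_zf(x)=f(x)+\langle z,x\rangle f(z)$. A pants relation is null-homologous, so its value is fixed by all the generators. If these values vanish, then $f$ descends by (T1) to a homomorphism $L$ on $H_1(\Sigma)$, which is equivariant by the same formula. The equality $f(a)=L([a])$ holds on $\T$, hence on all nonseparating curves.
\end{proof}

\subsection{Homologous curves and generators of the Torelli group}

\begin{lemma}\label{paths}
Let $h\ge3$. Any two nonseparating curves on $\Sigma$ that are homologous modulo boundary classes are joined by a sequence of such curves with the following property. Consecutive curves are disjoint and cut $\Sigma$ into two pieces, and either both pieces have positive genus or one is a pair of pants.
\end{lemma}

\begin{proof}
On a closed surface of genus at least $3$, homologous nonseparating curves are joined by a sequence of homologous curves in which consecutive ones are disjoint \cite{Putman1,HM}. Apply this after capping the boundary of $\Sigma$ with discs. Each step lifts to a pair of disjoint curves on $\Sigma$, with both pieces of positive genus. Two lifts of the same curve are related by an isotopy that crosses one disc at a time, and each crossing is a step that cuts off a pair of pants.
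\end{proof}

\begin{theorem}[Church--Putman \cite{CP}, building on \cite{Putman2}]\label{CP}
Let $g\ge3$. The surface of genus $g$ with one boundary component contains $g$ disjoint handles and blocks $P_J$ of genus $3$, indexed by the $3$-element subsets $J\subset\{1,\dots,g\}$, with the following properties. The block $P_J$ contains the handles indexed by $J$ and is disjoint from the others, and the Torelli groups of the $P_J$ generate $\I_{g,1}$.
\end{theorem}

\section{Low-dimensional representations of the mapping class groups}\label{secMod}

Let $S$ be a surface of genus $g\ge3$ with one boundary component, $G=\M_{g,1}$ its mapping class group, and $H=H_1(S,\Z)$. Given a representation of $G$, we write $N_a$ for the operator $T_a-1$.

A \emph{system of level $j$} is a tuple $\ba=(a_1,\dots,a_j)$ of disjoint curves with connected complement. The group $G$ acts transitively on the systems of each level. Let $S_{\ba}$ be the surface cut along $\ba$, which has genus $g-j$. The stabilizer $G_{\ba}$ is the image of $\M(S_{\ba})$. The image of $H_1(S_{\ba})$ in $H$ is the orthogonal complement $\ba^\perp$. We put $Z(\ba)=N_{a_1}\cdots N_{a_j}$.

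Most of this section is the proof of the following criterion.

\begin{proposition}\label{criterion}
Let $V$ be a nonzero representation of $G$ on which $Z(\ba)=0$ for the systems of some level $m\le g-2$. Then $\I_{g,1}$ fixes a nonzero vector of $V$.
\end{proposition}

\subsection{Affine families}

A curve $b$ is \emph{dual} to $a_i$ in $\ba$ if it meets $a_i$ once and misses the other curves of $\ba$. Replacing $a_i$ by $b$ then gives a system $\ba[i\to b]$.

\begin{definition}
A \emph{family of level $j$} is a $G$-equivariant map $v$ from the set of systems of level $j$ to $V$. It is \emph{affine} if $N_bv(\ba)$ is fixed by $G_{\ba[i\to b]}$ whenever $b$ is dual to $a_i$ in $\ba$.
\end{definition}

A family of level $j$ amounts to a vector fixed by the stabilizer of one system of level $j$.

Let $k<m$ be the largest level at which $Z(\ba)\ne0$, and let $\ba$ have level $k$. For every nonseparating curve $z$ of $S_{\ba}$, we have $N_zZ(\ba)=0$. The twists along such curves generate $G_{\ba}$, so
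\begin{equation}\label{top}
G_{\ba}\text{ acts trivially on }Z(\ba)V.
\end{equation}
A nonzero vector of $Z(\ba)V$ therefore defines a family $v$ with $v(\ba')\in Z(\ba')V$ for all $\ba'$. This family is affine, because $N_bZ(\ba)V\subset Z(\ba[i\to b])V$.

From now on, let $v$ be a nonzero affine family whose level $j$ is \emph{minimal}. Note that $g-j\ge3$. We will show that $v(\ba)$ is fixed by $\I_{g,1}$. When some slots of a system are occupied by a fixed system $\bc$, we write only the curves in the remaining slots.

\begin{lemma}\label{minimal}
Let $\bc$ be a system of level less than $j$, placed in some of the slots. Let $P\subset S_{\bc}$ be a block of genus smaller than that of $S_{\bc}$. Let $u$ be a linear combination of vectors $v(\ba)$, where each $\ba$ extends $\bc$ by curves in $P$. If $G_{\bc}$ fixes $u$, then $u=0$.
\end{lemma}

\begin{proof}
The vector $u$ defines a family of smaller level, and it suffices to show that this family is affine. Let $b$ be dual to $c_i$ in $\bc$, and put $\bc'=\bc[i\to b]$. The curve $c_i$ becomes an arc of $S_{\bc'}$ joining two boundary components. Choose a Lickorish system on $S_{\bc'}$ as in (T3). We must show that the twist along each of its curves $z$ fixes $N_bu$.

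If $z$ misses $c_i$, then $T_z$ fixes $u$ and commutes with $T_b$. Suppose that $z$ meets $c_i$. The complement of $\bc\cup b\cup z$ is connected, and its genus is one less than that of $S_{\bc}$. So an element of $G_{\bc}$ moves $P$ into this complement. Since that element fixes $u$, we may assume that $P$ misses $b$ and $z$. For each term $v(\ba)$ of $u$, the curve $b$ is now dual to $c_i$ in $\ba$, and $z$ misses the system obtained by replacing $c_i$ by $b$. As $v$ is affine, $T_z$ fixes $N_bv(\ba)$.
\end{proof}

\subsection{Changing one curve}

\begin{lemma}\label{oneslot}
Let a system $\bc$ occupy all slots but one. There is a homomorphism $L_{\bc}:\bc^\perp\to V$ such that $v(a)=L_{\bc}([a])$ for all nonseparating curves $a$ of $S_{\bc}$.
\end{lemma}

\begin{proof}
Let $a,b$ be curves of $S_{\bc}$ meeting once, with $\langle b,a\rangle=1$. The vector $N_bv(a)$ is fixed by $G_{(b,\bc)}$, which acts transitively on the possible $a$. So it depends only on $b$, and we denote it by $v'(b)$.

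Put $e=T_ba$. Then $T_ae=b$ and $\langle\bar a,e\rangle=1$. Hence $v(e)=v(a)+v'(b)$ and $v(b)=v(e)+v'(\bar a)$, which gives
\[
v(a)+v(b)-v(e)=v(b)-v'(b)=v(a)+v'(\bar a).
\]
This vector is fixed by $G_{(b,\bc)}$ and by $G_{(a,\bc)}$, hence by $G_{\bc}$ by (T2). It vanishes by Lemma \ref{minimal}, since $a,b,e$ lie in a block of genus $1$. Thus $v'=v$, and \eqref{transv} holds for $v$. The values of $v$ on the pants relations are fixed by $G_{\bc}$, by Lemma \ref{linear}, so they vanish by Lemma \ref{minimal}. Lemma \ref{linear} now gives an equivariant homomorphism $L_{\bc}:H_1(S_{\bc})\to V$ inducing $v$. This applies to every slot.

The kernel of $H_1(S_{\bc})\to H$ is generated by the classes $\delta_l$, where $\delta_l$ is the boundary of an annular neighbourhood of $c_l$. Fix $l$. Then $u(\bc)=L_{\bc}(\delta_l)$ is a family of level $j-1$, and it remains to show that it is affine.

Let $b$ be dual to $c_i$ in $\bc$, with $\langle b,c_i\rangle=1$. Put $\bc'=\bc[i\to b]$, and let $\Sigma'$ be the complement of $\bc\cup b$. Formula \eqref{transv} in the slot of $c_i$ gives
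\[
N_bL_{\bc}(x)=L_{\bc'}(x)
\]
for every nonseparating curve $x$ of $\Sigma'$, and hence for every $x\in H_1(\Sigma')$. One class in $H_1(\Sigma')$ represents $\delta_l$ for both $\bc$ and $\bc'$. This is clear for $l\ne i$, and for $l=i$ we take the boundary of a neighbourhood of $c_i\cup b$. Therefore $N_bu(\bc)=u(\bc')$, which is fixed by $G_{\bc'}$. So $u$ is affine, and $u=0$ by the minimality of $j$.
\end{proof}

\subsection{Changing two curves}

Two systems are \emph{homologous} if their corresponding curves have the same classes in $H$.

\begin{lemma}\label{twoslots}
If $\ba$ and $\ba'$ are homologous and differ in at most two slots, then $v(\ba)=v(\ba')$.
\end{lemma}

\begin{proof}
By Lemma \ref{oneslot}, we may assume $j\ge2$. Let $\bc$ occupy the other $j-2$ slots, let $\Sigma=S_{\bc}$, and let $C\subset H$ be the span of the classes of $\bc$. Lemma \ref{oneslot} gives homomorphisms $A_a$ and $B_x$ with
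\[
v(a,x)=A_a([x])=B_x([a]).
\]
We must show that $A_a=A_{a'}$ if $[a]=[a']$.

For $\delta\in C$, put $D_\delta(x)=B_x(\delta)$. This is a $G_{\bc}$-equivariant function of the nonseparating curve $x$ of $\Sigma$. Let $P\subset\Sigma$ be a block of genus $2$, and write $\delta=\sum_in_i[a_i]$ with the $a_i$ nonseparating in the complement of $P$. For $x\subset P$ we have $D_\delta(x)=\sum_in_iA_{a_i}([x])$, which is linear in $[x]$. So $D_\delta$ satisfies \eqref{transv} and the pants relations. By Lemma \ref{linear}, it extends to a homomorphism $H_1(\Sigma)\to V$. This homomorphism is additive in $\delta$.

Let $a,a'$ be consecutive curves in a sequence as in Lemma \ref{paths}. Then $[a]-[a']\in C$, and $a,a'$ have the same orthogonal complement $\Lambda$ in $H_1(\Sigma)$. The group $\Lambda$ is generated by the first homology of the two pieces of $\Sigma\setminus(a\cup a')$. If one piece is a pair of pants, then the other piece suffices. Hence $\Lambda$ is generated by curves $x$ that are nonseparating in a piece. For such $x$,
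\[
A_a([x])-A_{a'}([x])=B_x([a]-[a'])=D_{[a]-[a']}(x).
\]
So $A_a-A_{a'}=D_{[a]-[a']}$ on $\Lambda$. Summing along a sequence that joins two homologous curves proves the lemma.
\end{proof}

\subsection{Changing three curves}

\begin{lemma}\label{threeslots}
Let $\bc$ occupy all slots but three, and let $P\subset S_{\bc}$ be a block of genus $3$. If $\ba$ and $\ba'$ are homologous and extend $\bc$ by curves in $P$, then $v(\ba)=v(\ba')$.
\end{lemma}

\begin{proof}
The genus $h$ of $S_{\bc}$ is at least $6$. Let $a$ be a nonseparating curve of $S_{\bc}$. Put $\Lambda=(a,\bc)^\perp\subset H$, and let $\Lambda_0$ be its radical. Call a pair $(x,y)$ in $\Lambda$ \emph{admissible} if $\langle x,y\rangle=0$ and $x,y$ extend to a basis of $\Lambda/\Lambda_0$. Such a pair is represented by curves $\tilde x,\tilde y$ that extend $(a,\bc)$ to a system. By Lemma \ref{twoslots},
\[
\Phi_a(x,y)=v(a,\tilde x,\tilde y)
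\]
is well defined. By Lemma \ref{oneslot}, $\Phi_a(x,\cdot)$ extends to a homomorphism on $x^\perp\cap\Lambda$, and similarly in the other variable.

It suffices to prove $\Phi_a=\Phi_{a'}$ for homologous curves $a,a'\subset P$. By Lemma \ref{paths} for $P$, we may assume that $a$ and $a'$ are disjoint and cobound a subsurface of genus $1$ or $2$. In the case of genus $1$, there is a homologous curve $a''$ in $S_{\bc}$ that cobounds subsurfaces of genus $2$ with $a'$ and of genus $3$ with $a$. So it is enough to treat curves $a,a'$ of $S_{\bc}$ that cobound a subsurface $\Sigma_1$ of genus $p\in\{2,3\}$. The other piece $\Sigma_2$ of $S_{\bc}$ then has genus $h-1-p\ge2$.

Put $\Delta=\Phi_a-\Phi_{a'}$. Let $\Lambda_i$ be the image of $H_1(\Sigma_i)$ in $H$, so that $\Lambda=\Lambda_1+\Lambda_2$. Writing $x=x_1+x_2$ with $x_i\in\Lambda_i$, we obtain a well-defined pairing $\langle x,y\rangle_1=\langle x_1,y\rangle$ on $\Lambda$.

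\smallskip\noindent\emph{Step 1. The homomorphism $\Delta(x,\cdot)$ vanishes on all $y\in x^\perp\cap\Lambda$ with $\langle x,y\rangle_1=0$, and similarly in the other variable.}

Such $y$ form the group $(x^\perp\cap\Lambda_1)+(x^\perp\cap\Lambda_2)$. Since $\Sigma_i$ has genus at least $2$, the group $x^\perp\cap\Lambda_i$ is generated by classes $y$ for which $(x,y)$ is admissible. Such a class $y$ is represented by a nonseparating curve of $\Sigma_i$, which can be used for both $\Phi_a$ and $\Phi_{a'}$. The two systems then differ in only two slots, so $\Delta(x,y)=0$ by Lemma \ref{twoslots}.

\smallskip\noindent\emph{Step 2. $\Delta$ vanishes on a model pair.}

Choose a Lickorish system $\T$ on $S_{\bc}$ in which $a$ and $a'$ are the two opposite meridians of the handle with index $p+1$. The curve $b=l_{p+1}$ meets each of them once, and all other curves of $\T$ can be made disjoint from both. Orient the curves so that $\langle m_i,l_i\rangle=1$, and put
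\[
x_0=[m_1]+[m_{p+2}],\qquad y_0=[l_1]-[l_{p+2}],\qquad u=\Delta(x_0,y_0).
\]
The pair $(x_0,y_0)$ is admissible, and $\langle x_0,y_0\rangle_1=1$.

We claim that $G_{\bc}$ fixes $u$. Let $z\in\T\setminus\{b\}$. Then $T_zu=\Delta(T_zx_0,T_zy_0)$. The class of $z$ lies in $\Lambda_1$ or $\Lambda_2$, and it is orthogonal to at least one of $x_0,y_0$. If it is orthogonal to $x_0$, then
\[
T_zu=u+\langle z,y_0\rangle\Delta(x_0,z)=u
\]
by Step 1. The other case is symmetric.

Next, $x_0$ and $y_0$ are orthogonal to $b$. So we may compute $\Phi_a(x_0,y_0)$ and $\Phi_{a'}(x_0,y_0)$ with curves $\tilde x,\tilde y$ and $\tilde x',\tilde y'$ disjoint from $b$. By \eqref{transv} and Lemma \ref{twoslots},
\[
N_bu=\langle b,a\rangle\bigl(v(b,\tilde x,\tilde y)-v(b,\tilde x',\tilde y')\bigr)=0.
\]
This proves the claim. The curves $a,a'$, and curves representing $x_0,y_0$ in the complement of either of them, can be chosen in a block of genus $p+2<h$. So $u=0$ by Lemma \ref{minimal}.

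\smallskip\noindent\emph{Step 3. $\Delta$ vanishes on every admissible pair $(x,y)$.}

By Step 1, we may assume $\langle x,y\rangle_1\ne0$. Then $x\equiv q_1\alpha_1+q_2\alpha_2$ modulo $\Lambda_0$, where $q_1q_2\ne0$ and $\alpha_i\in\Lambda_i$ is primitive modulo $\Lambda_0$. Choose $\beta_i\in\Lambda_i$ with $\langle\alpha_i,\beta_i\rangle=1$. Choose also $w_i\in\Lambda_i$, primitive modulo $\Lambda_0$ and orthogonal to $\alpha_i,\beta_i$. Put
\[
y'=(q_2\beta_1+w_1)+(-q_1\beta_2+w_2).
\]
Then $(x,y')$ is admissible, and $\langle x,y'\rangle_1=q_1q_2\ne0$.

Each of the two summands of $y'$ is represented by a nonseparating curve of the corresponding piece. Hence $y'=\gamma y_0$ for some $\gamma\in G_{\bc}$ fixing $a$ and $a'$. By Step 1, $\Delta(x,y)$ is a rational multiple of $\Delta(x,y')$. By Step 1 in the other variable, $\Delta(x,y')$ is a multiple of $\Delta(\gamma x_0,y')=\gamma u=0$.
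\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Take the handles of Theorem \ref{CP}, and let $a_i$ be a nonseparating curve in the $i$th handle for $1\le i\le j$. Let $\gamma$ be an element of the Torelli group of $P_J$. The system $\gamma\ba$ is homologous to $\ba$, and it differs from $\ba$ in at most three curves, all lying in $P_J$. By Lemmas \ref{twoslots} and \ref{threeslots}, $\gamma v(\ba)=v(\ba)$. These elements $\gamma$ generate $\I_{g,1}$.
\end{proof}

\subsection{Proof of Theorem \ref{introMod}}

\begin{theorem}\label{thmMod}
Let $g\ge3$. Every representation of $\M_{g,1}$, and hence of its quotient $\M_g$, of dimension less than $6^{\lfloor g/3\rfloor}$ is polynomial.
\end{theorem}

\begin{proof}
We may assume that the representation $V$ is irreducible. Put $m=\lfloor g/3\rfloor\le g-2$. The surface $S$ contains $m$ disjoint blocks of genus $3$. The mapping class group of such a block is perfect, and it has no nontrivial representation of dimension less than $6$ \cite{FH,Korkmaz}. By Lemma \ref{degree}, $Z(\ba)=0$ for the systems of level $m$. By Proposition \ref{criterion}, the subrepresentation $V^{\I_{g,1}}$ is nonzero, so it equals $V$.

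Write $V=A\otimes B$ as in Theorem \ref{BMS}. Suppose that $B$ is nontrivial. Since $\dim B\le\dim V$, the products of level $m$ also vanish on $B$. Let $\ba$ have the largest level at which $Z(\ba)$ is nonzero on $B$. This level is positive. Since $T_{a_1}\in G_{\ba}$, we have $N_{a_1}Z(\ba)=0$ on $B$ by \eqref{top}. But $N_{a_1}$ is diagonalizable on $B$ and is a factor of $Z(\ba)$. So $Z(\ba)=0$ on $B$, a contradiction. Hence $V=A$.
\end{proof}

\section{Applications and a question}\label{secApp}

\begin{proof}[Proof of Corollary \ref{corFaithful}]
The Torelli group contains a nonabelian free group, so it does not embed in a unipotent group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corRigid}]
Let $\Gamma'$ be the arithmetic quotient of $\Gamma$ and $K$ the kernel. The representation $V$ is an algebraic representation of $\Gamma'$, and there are finitely many of these of bounded dimension. By the semisimplicity in Theorem \ref{BMS}, $H^1(\Gamma',\End V)=0$. So $H^1(\Gamma,\End V)$ embeds in $\Hom_{\Gamma'}(H_1(K,\C),\End V)$. The element $-1\in\Gamma'$ acts trivially on $\End V$, and it acts by $-1$ on $H_1(K,\C)$ by \cite{Johnson,Kawazumi}. Hence this space is zero.
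\end{proof}

\begin{proof}[Proof of Corollary \ref{corAbelian}]
Let $\mathbb W$ be the variation of Hodge structure on the rational first cohomology of the fibres. Its monodromy is semisimple \cite[Section 4.2]{Deligne}. By Theorem \ref{thmMod} and the theorem of the fixed part, $\mathbb W$ is a sum of variations $\mathbb V_\lambda\otimes M_\lambda$. Here $\mathbb V_\lambda$ is the standard variation attached to the irreducible symplectic representation with partition $\lambda$, and $M_\lambda$ is a constant Hodge structure. The Hodge level of $\mathbb V_\lambda$ is $|\lambda|$, and that of $\mathbb W$ is at most $1$. So only $|\lambda|\le1$ occurs, and $M_{(1)}$ has type $(0,0)$. A polarized abelian scheme is determined up to isogeny by its rational variation of Hodge structure \cite[Section 4.4]{Deligne}.
\end{proof}

\begin{remark}
Theorem \ref{introAut} also removes the hypothesis of algebraicity from \cite[Theorem 4.1]{HK} in its range. An irreducible representation $V$ of $\Aut(F_n)$ of dimension less than $2^{\lfloor n/6\rfloor/2}$ has $H^1(\Aut(F_n),V)\ne0$ only if it is one of the two summands of $H_1(\IA_n,\C)$.
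\end{remark}

Remark \ref{sharp} suggests the optimal ranges.

\begin{question}
For large $n$ and $g$, is every representation of $\Aut(F_n)$ of dimension less than $2^n-2$, and every representation of $\M_{g,1}$ of dimension less than $(3^g-1)/2$, polynomial?
\end{question}

\end{document}
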